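\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}
\newtheorem{teor}{Theorem}[section]
\newtheorem{lema}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{coro}[teor]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teor]{Definition}
\newtheorem{hipo}[teor]{Hypothesis}
\newtheorem{nota}[teor]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\mA}{\mathcal A}
\newcommand{\mF}{\mathcal F}
\newcommand{\mL}{\mathcal L}
\newcommand{\W}{\Omega}
\newcommand{\w}{\omega}
\newcommand{\G}{\Gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\bz}{\mathbf z}
\newcommand{\bw}{\mathbf w}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\be}{\mathbf e}
\newcommand{\wit}{\widetilde}
\newcommand{\n}[1]{\left\|#1\right\|}
\newcommand{\lsm}{\left[\begin{smallmatrix}}
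\newcommand{\rsm}{\end{smallmatrix}\right]}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Zero exponents of linear Hamiltonian systems]
{Zero Lyapunov exponents of nonautonomous linear Hamiltonian systems:
Weyl solutions and partial determinism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study families of linear Hamiltonian systems with bounded ergodic
coefficients which are perturbed in a positive semidefinite direction.
Kotani and Simon proved that a matrix potential is determined by its past
if all the Lyapunov exponents vanish on a set of parameters of positive
measure. We treat the case in which only some of them vanish, which is the
one that governs the absolutely continuous spectrum. If $2k$ exponents
vanish on such a set, then the past determines a $k\times k$ block of the
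Green matrix at each nonreal parameter. It follows that Kotani's determinism
theorem holds for every irreducible real hopping of finite range, and that
on a strip the number of positive exponents is, at almost every energy, at
least the rank of the prediction error of the potential. For constant
systems driven in degenerate directions by a noise with full conditional
support, a zero exponent occurs at almost every parameter only if some
bounded solution does not feel the noise. No independence, Markov property,
mixing or domination is assumed.
\end{abstract}
\maketitle

\section{Introduction}
A family of nonautonomous linear systems can be hyperbolic in two senses.
The uniform one is the exponential dichotomy, and the measurable one is the
absence of zero Lyapunov exponents. For the families of $2n$-dimensional
Hamiltonian systems
\begin{equation}\label{1.fam}
 \bz'=\big(H(\w{\cdot}t)+\lambda J^{-1}\G(\w{\cdot}t)\big)\,\bz\,,
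 \qquad \G\ge0\,,
\end{equation}
a great deal is known about the first property. Johnson \cite{john} proved
that, under the definiteness condition of Atkinson, it holds for every
nonreal $\lambda$, and that the Weyl functions are Herglotz.
N\'u\~nez and Obaya \cite{nuob} removed that condition for a class of
degenerate directions $\G$: the only obstruction to the dichotomy is then a
bounded solution which does not feel the parameter. They also determined,
under a nonoscillation condition, a half-line of real values of $\lambda$ on
which the dichotomy persists. The book of Johnson {\em et al.}~\cite{jonnf}
contains a systematic account of the theory.

This paper concerns the second property, at real values of $\lambda$, where
the dichotomy can fail on whole intervals. For $n=1$ the basic result is due
to Kotani \cite{kota} (see Simon \cite{simo} for discrete time). If the
exponent of an ergodic Schr\"odinger equation vanishes on a set of energies
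of positive measure, then the potential is {\em deterministic\/}: its past
determines its future. So any amount of unpredictability destroys the
absolutely continuous spectrum.

Kotani and Simon \cite{kosi} studied the case $n>1$. They proved that the
energies with exactly $2k$ zero exponents form an essential support of the
absolutely continuous spectrum of multiplicity $2k$, and that the potential
is deterministic if {\em all\/} the exponents vanish on a set of positive
measure. The case of total vanishing is developed for Hamiltonian systems in
\cite{jono} and \cite{jonnf}, and for symplectic cocycles by Xu \cite{xu}.
But the absence of absolutely continuous spectrum is a question about the
{\em smallest\/} nonnegative exponent, on which this determinism theorem is
silent. Its hypothesis can even be impossible to fulfil: if a weak second
neighbor hopping is added to the discrete Laplacian and the potential is
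small, then the largest exponent is positive at every energy.

The positivity of the smallest exponent is known for independent
coefficients, by the algebraic criteria of Guivarc'h and Raugi \cite{gura}
and of Goldsheid and Margulis \cite{goma}; see \cite{klls,boum} for
applications to strips and to differential systems. Methods of this kind
extend to processes with a Markov or product structure. In another
direction, Ge, Jitomirskaya and You \cite{gejy} have built a Kotani theory
for quasi-periodic operators with a two-dimensional dominated center. As far
as we know, no determinism theorem was available for a general ergodic
process with only some zero exponents. To prove one is the purpose of this
paper.

We now describe the sections together with their results.
Section~\ref{sec2} fixes the setting and collects the known facts that we
use.

In Section~\ref{sec3} we prove the general result, Theorem~\ref{3.main}.
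If $2k$ exponents of \eqref{1.fam} vanish on a set of positive measure, then
for each nonreal $\lambda$ there are $k$ independent Weyl solutions which no
possible future can scatter back into each other. When the Weyl functions
$M^\pm$ exist, this means that the past determines the bilinear form
$(M^+-M^-)^{-1}$ on a $k$-dimensional subspace. The proof has two parts. On
the real line we apply the invariance principle of Ledrappier \cite{ledr} to
the central quotient of the Oseledets filtration. The idea of recovering
Kotani's theorem for $n=1$ from this principle should also be credited to
\cite{ledr}. For $k<n$ the resulting identity involves a subspace which is
defined only for real $\lambda$, and so it cannot be continued analytically.
The second part eliminates this subspace by comparing many futures of one
past, and continues the algebraic relations which remain.

Section~\ref{sec4} deals with constant systems driven by a noise with full
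conditional support, which acts in directions of rank one.
Theorem~\ref{4.main} is a measurable counterpart of the alternative of
\cite{nuob}: for almost every real $\lambda$, there is a zero exponent if and
only if there is a nonzero bounded solution which does not feel the noise.

In Section~\ref{sec5} we turn to difference operators, for which no
condition on the support is needed. Theorem~\ref{5.scalar} states that, for
any irreducible real hopping of finite range, a nondeterministic potential
has no zero exponent at almost every energy, and hence no absolutely
continuous spectrum. Theorem~\ref{5.strip} states that, on a strip, $2k$ zero
exponents force the potential to be predictable on a $k$-dimensional
invariant subspace of its mean. The determinism theorem of \cite{kosi}, for
bounded potentials, is the case of maximal $k$. Two consequences are the
sharp inequality
\[
 \text{number of positive exponents}\;\ge\;
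 \text{rank of the prediction error}
\]
for diagonal potentials, and the fact that a single nondeterministic
boundary row destroys all the absolutely continuous spectrum of a strip.

\section{Preliminaries}\label{sec2}
We write $\C^+:=\{\lambda\in\C\,|\;\Ima\lambda>0\}$ and
$J:=\lsm0_n&-I_n\\I_n&0_n\rsm$. The symbols $A^T$ and $A^*$ denote the
transpose and the conjugate transpose, and $\mathfrak{sp}(n,\R)$ is the set of
real matrices $H$ for which $JH$ is symmetric. If $Y\subseteq\C^{2n}$ is a
subspace, $Y^\perp$ is its orthogonal for the bilinear form $\bu^TJ\bv$; and
$Y$ is a {\em Lagrange plane\/} if $Y^\perp=Y$. A matrix $Q$ {\em vanishes
on\/} $Y$ if $\bu^TQ\,\bv=0$ for all $\bu,\bv\in Y$.

It is convenient to identify a system with its coefficients. We fix a bound,
and let $\W$ be the set of pairs $\w=(H_\w,\G_\w)$ of measurable matrix-valued
functions on $\R$ which obey that bound, with
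$H_\w(t)\in\mathfrak{sp}(n,\R)$ and with $\G_\w(t)$ real, symmetric and
positive semidefinite. With the weak$^*$ topology of $L^\infty$, $\W$ is a
compact metrizable space. We denote by $\w{\cdot}t$ the translate of $\w$ by
$t$. The {\em past\/} and the {\em future\/} of $\w$ are its restrictions to
$(-\infty,0)$ and $[0,\infty)$. We consider the systems
\begin{equation}\label{2.fam}
 \bz'=H^\lambda_\w(t)\,\bz\,,\qquad\text{where }\;
 H^\lambda_\w:=H_\w+\lambda J^{-1}\G_\w\,,
\end{equation}
and refer to one of them as \eqref{2.fam}$^\lambda_\w$. The fundamental matrix
$U(t,\w,\lambda)$ with $U(0,\w,\lambda)=I_{2n}$ is jointly continuous, and
entire in $\lambda$. If $\bz$ solves \eqref{2.fam}$^\lambda_\w$ and $\bw$
solves \eqref{2.fam}$^\mu_{\wit\w}$, then
\begin{equation}\label{2.lagr}
 (\bz^TJ\,\bw)'=\bz^TJ\,(H^\mu_{\wit\w}-H^\lambda_\w)\,\bw\,,\qquad
 (\bz^*J\,\bz)'=2i\Ima\lambda\;\bz^*\G_\w\,\bz\,.
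\end{equation}

Let $m_0$ be a Borel probability measure on $\W$ which is invariant and
ergodic for $\w\mapsto\w{\cdot}1$, and let $\W_0:=\Supp m_0$.

\begin{defi}
The family \eqref{2.fam}$^\lambda$ has {\em exponential dichotomy over
$\W_0$} if there are continuous projections $\Pi(\w,\lambda)$, $\w\in\W_0$,
with $U(1,\w,\lambda)\,\Pi(\w,\lambda)=\Pi(\w{\cdot}1,\lambda)\,
U(1,\w,\lambda)$, such that the solutions starting in the range
$l^+(\w,\lambda)$ decay at $+\infty$, and those starting in the kernel
$l^-(\w,\lambda)$ decay at $-\infty$, exponentially and uniformly in $\w$.
The solutions starting in $l^+(\w,\lambda)$ are the {\em Weyl solutions}.
\end{defi}

\begin{hipo}\label{2.hipo}
The family \eqref{2.fam}$^\lambda$ has exponential dichotomy over $\W_0$ for
every $\lambda\in\C^+$.
\end{hipo}

\begin{nota}\label{2.nota}
(a)~A family \eqref{1.fam} over a compact flow with an ergodic measure enters
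this setting through the map which sends each point to its coefficients. The
time $\tau$ map is ergodic for all but countably many $\tau$, and we can
rescale the time to have $\tau=1$. Hypothesis~\ref{2.hipo} holds under the
Atkinson condition \cite{john}, and also in the first case of the alternative
of \cite{nuob}.

(b)~The set $\W_0$ is chain recurrent. Hence Hypothesis~\ref{2.hipo} holds if
and only if no system with $\w\in\W_0$ and $\lambda\in\C^+$ has a nonzero
bounded solution: see \cite{sase,selg}.
\end{nota}

\begin{defi}
Let $m_\w$ be the conditional measure of $m_0$ given the past of $\w$. The
set of {\em possible futures\/} of $\w$ is $\mF(\w):=\Supp m_\w$. It is a
compact set of elements of $\W$ with the same past as $\w$.
\end{defi}

We list the standard facts which will be needed.
\begin{itemize}
\item[\bf p1.] Under Hypothesis~\ref{2.hipo}, $\Pi$ is continuous on
$\W_0\times\C^+$ and holomorphic in $\lambda$. (The Green function of the
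dichotomy is locally given by a Neumann series in $\lambda$.) The spaces
$l^\pm(\w,\lambda)$ are Lagrange planes, and $l^-(\w,\lambda)$ depends only on
the past. See \cite{jonnf}.
\item[\bf p2.] For $\lambda\in\R$, the $2n$ Lyapunov exponents for $m_0$ are
symmetric about $0$. We denote by $2k(\lambda)$ the number of those which
vanish. Let $E^u(\w,\lambda)\subseteq\C^{2n}$ be the space of initial data of
the solutions which decay exponentially at $-\infty$. It is the
complexification of a real space, it depends only on the past, and it is
jointly measurable. By the Oseledets theorem \cite{arno}, for $m_0$-a.e.~$\w$
we have $\dim E^u=n-k(\lambda)$ and $(E^u)^\perp=E^u\oplus E^c$, where $E^c$
is the Oseledets space of the exponent $0$. Any measurable invariant
subbundle is the sum of its intersections with the Oseledets spaces.
\item[\bf p3.] For $m_0$-a.e.~$\w$ we have $\w\in\mF(\w)\subseteq\W_0$.
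Moreover, if $x\ge0$ is an integer and $\wit\w{\cdot}x\in\mF(\w{\cdot}x)$,
then $\wit\w\in\mF(\w)$. This is so because conditioning on a larger
$\sigma$-algebra can only reduce the support, almost surely.
\item[\bf p4.] A bounded holomorphic function on $\C^+$ has nontangential
limits at a.e.~real point (Fatou). A holomorphic function on $\C^+$ with
nontangential limit $0$ on a set of positive measure is identically zero
(Luzin and Privalov). See \cite{koos}.
\end{itemize}

The next result is the invariance principle of Ledrappier \cite{ledr} (see
also \cite{avvi}), in the particular case of an invariant measure carried by
a graph. Note that the past of $\w{\cdot}(-1)$ is a function of the past of
$\w$, and that the translates of the past generate the Borel
$\sigma$-algebra.

\begin{teor}\label{2.ledr}
Let $A\colon\W\to GL(N,\R)$ be a measurable function of the past, with $A$ and
$A^{-1}$ bounded. Suppose that all the Lyapunov exponents of the cocycle
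defined by $A$ over $\w\mapsto\w{\cdot}(-1)$ vanish. If $\xi$ is a measurable
field of lines in $\R^N$ with $A(\w)\,\xi(\w)=\xi(\w{\cdot}(-1))$ for
$m_0$-a.e.~$\w$, then $\xi$ agrees $m_0$-a.e.~with a function of the past.
\end{teor}

We close the section with the boundary behavior of the Lagrange planes.

\begin{lema}\label{2.lema}
Suppose that Hypothesis~\ref{2.hipo} holds, and let $\w\in\W_0$. For
a.e.~$\lambda\in\R$,
\begin{itemize}
\item[\rm(i)] $l^\pm(\w,\mu)$ and $\Pi(\w,\mu)$ have nontangential limits
$l^\pm(\w,\lambda)$ and $\Pi(\w,\lambda)$ as $\mu\to\lambda$ in $\C^+$, and
$l^\pm(\w,\lambda)$ are complementary Lagrange planes;
\item[\rm(ii)] $E^u(\w,\lambda)\subseteq l^-(\w,\lambda)\subseteq
E^u(\w,\lambda)^\perp$.
\end{itemize}
\end{lema}
\begin{proof}
(i) Let $\bz=\lsm\bz_1\\\bz_2\rsm$ be a solution with
$\bz(0)\in l^\pm(\w,\mu)$. By \eqref{2.lagr},
\begin{equation}\label{2.sign}
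 \pm\Ima\big(\bz_1^*(0)\,\bz_2(0)\big)=
 \Ima\mu\int_{\pm t\ge0}\bz^*\G_\w\,\bz\,dt\ge0\,.
\end{equation}
So $\n{\bz_2\mp i\bz_1}\le\n{\bz_2\pm i\bz_1}$ on $l^\pm(\w,\mu)$. This plane
is therefore a graph $\bz_2\mp i\bz_1=W^\pm(\mu)(\bz_2\pm i\bz_1)$, with
$W^\pm$ holomorphic and $\n{W^\pm}\le1$. By {\bf p4}, $W^\pm$ have limits
almost everywhere. The determinant of the two corresponding bases is bounded,
holomorphic and without zeros, so its limit is nonzero almost everywhere.

(ii) Let $\bu$ be a solution of \eqref{2.fam}$^\lambda_\w$ which decays
exponentially at $-\infty$, and let $\bz$ be a solution of
\eqref{2.fam}$^{\lambda+i\eta}_\w$ with $\bz(0)\in l^-(\w,\lambda+i\eta)$. By
\eqref{2.lagr}, the Cauchy--Schwarz inequality and \eqref{2.sign},
\[
 |\bu^T(0)\,J\,\bz(0)|=\eta\,\Big|\int_{-\infty}^0\bu^T\G_\w\,\bz\,dt\Big|
 \le\sqrt\eta\;\n{\bz(0)}\Big(\int_{-\infty}^0\bu^*\G_\w\,\bu\,dt\Big)^{1/2}.
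\]
Letting $\eta\to0^+$ gives $\bu(0)\in l^-(\w,\lambda)^\perp=l^-(\w,\lambda)$.
The second inclusion follows by taking orthogonals.
\end{proof}

\section{Zero exponents and prediction of the Weyl solutions}\label{sec3}
Throughout this section Hypothesis~\ref{2.hipo} is in force. Let
$\w,\wit\w\in\W_0$ have the same past. The projections $\Pi(\w,\lambda)$ and
$\Pi(\wit\w,\lambda)$ have the same kernel $l^-$, and their difference takes
values in $l^-$. Since $l^\pm$ are Lagrange planes, it follows that
\begin{equation}\label{3.Q}
 Q(\w,\wit\w,\lambda):=J\,\big(\Pi(\wit\w,\lambda)-\Pi(\w,\lambda)\big)
 =\Pi^T(\w,\lambda)\,J\,\Pi(\wit\w,\lambda)\,.
\end{equation}
Given a Weyl solution $\bw$ of \eqref{2.fam}$^\lambda_\w$, there is a unique
Weyl solution $\wit\bw$ of \eqref{2.fam}$^\lambda_{\wit\w}$ such that
$\wit\bw-\bw$ decays at $-\infty$, namely that with
$\wit\bw(0)=\Pi(\wit\w,\lambda)\,\bw(0)$. If $\bz$ is another Weyl solution of
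\eqref{2.fam}$^\lambda_\w$, then \eqref{2.lagr} and \eqref{3.Q} give
\begin{equation}\label{3.born}
 \bz^T(0)\,Q(\w,\wit\w,\lambda)\,\bw(0)=
 -\int_0^\infty\bz^TJ\,(H^\lambda_{\wit\w}-H^\lambda_\w)\,\wit\bw\,dt\,.
\end{equation}
So $Q$ measures the reflection produced by a change of the future. The main
result says that zero exponents suppress a part of this reflection.

\begin{teor}\label{3.main}
Suppose that Hypothesis~\ref{2.hipo} holds, and that $k(\lambda)\ge k\ge1$ on
a set of real $\lambda$ of positive measure. Then, for $m_0$-a.e.~$\w$ and
every $\lambda\in\C^+$, there exists a $k$-dimensional space $\mA$ of Weyl
solutions of \eqref{2.fam}$^\lambda_\w$ such that
\[
 \int_0^\infty\bz^TJ\,(H^\lambda_{\wit\w}-H^\lambda_\w)\,\wit\bw\,dt=0
 \qquad\text{for all $\bz,\bw\in\mA$ and all $\wit\w\in\mF(\w)$}\,.
\]
\end{teor}

\begin{nota}
Suppose that $l^\pm$ are represented by $\lsm I_n\\M^\pm\rsm$, and identify
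$\C^{2n}/l^-$ with the vectors $\lsm\mathbf 0\\\bv\rsm$. On them, the form
$J\,\Pi$ is the Green matrix $(M^+-M^-)^{-1}$. The theorem states that there
is a $k$-dimensional subspace of $\C^n$ on which this form is the same for
all the possible futures. For $k=n$ it says that the past determines $M^+$,
which is the classical statement.
\end{nota}

We first prove a result on the real line.

\begin{prop}\label{3.real}
For $m_0$-a.e.~$\w$ there exists a sequence $(\w_j)$, dense in $\mF(\w)$, such
that for a.e.~$\lambda\in\R$ all the matrices $Q(\w,\w_j,\lambda)$ vanish on
$E^u(\w,\lambda)^\perp$.
\end{prop}
\begin{proof}
By the Fubini theorem, for a.e.~$\lambda$ the conclusions of
Lemma~\ref{2.lema} hold for $m_0$-a.e.~$\w$. We fix such a $\lambda$, omit it
from the notation, and write $\kappa:=k(\lambda)$. The limit projections
$\Pi(\w)$ inherit the invariance under the cocycle. By
Lemma~\ref{2.lema}(ii), $\Pi(\w)$ annihilates $E^u(\w)$. It also preserves
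$E^u(\w)^\perp$, since $I_{2n}-\Pi(\w)$ takes values in $l^-(\w)$. Hence it
induces a projection $\widehat\Pi(\w)$ of rank $\kappa$ on the
$2\kappa$-dimensional space
\[
 F(\w):=E^u(\w)^\perp/E^u(\w)\,.
\]

We claim that $\widehat\Pi$ is a function of the past. We may assume that
$\kappa\ge1$. The space $F(\w)$ depends only on the past, and it is the
complexification of a real space, in which we choose an orthonormal basis as
a measurable function of the past. In these bases, the map
$F(\w)\to F(\w{\cdot}(-1))$ induced by $U(-1,\w)$ is a real matrix $A(\w)$.
It depends only on the past, and it is bounded together with its inverse. By
{\bf p2}, all its exponents vanish. The range of $\widehat\Pi$ is an invariant
field of complex subspaces of dimension $\kappa$. Seen as a field of real
subspaces of $\R^{4\kappa}$, it defines an invariant field of lines for
$\bigwedge^{2\kappa}(A\oplus A)$, whose exponents also vanish. By
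Theorem~\ref{2.ledr}, the range of $\widehat\Pi$ is a function of the past. So
is its kernel $l^-/E^u$, and the claim is proved.

Consequently, for $m_0$-a.e.~$\w$ and $m_\w$-a.e.~$\wit\w$, the map
$\Pi(\wit\w)-\Pi(\w)$ takes $E^u(\w)^\perp$ into $E^u(\w)$. By \eqref{3.Q},
$Q(\w,\wit\w)$ vanishes on $E^u(\w)^\perp$. This is a measurable condition on
$(\lambda,\w,\wit\w)$. So, for $m_0$-a.e.~$\w$ and $m_\w$-a.e.~$\wit\w$, it
holds for a.e.~$\lambda$. A set of full $m_\w$-measure contains a sequence
which is dense in $\mF(\w)$, and this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{3.main}]
We take $\w$ and $(\w_j)$ as in Proposition~\ref{3.real} and {\bf p3}. We can
assume that $\dim E^u(\w,\lambda)=n-k(\lambda)$ for a.e.~real $\lambda$. Let
$Q_j(\lambda):=Q(\w,\w_j,\lambda)$.

{\bf First step.} Let $\mathcal G$ be the Grassmannian of the
$(n+k)$-dimensional subspaces of $\C^{2n}$. For $N\ge1$, let $\mathcal V_N$ be
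the set of $N$-tuples of $2n\times2n$ complex matrices which vanish on a
common $Y\in\mathcal G$. The pairs formed by such a tuple and such a $Y$
constitute a closed algebraic set, and $\mathcal G$ is projective. By the main
theorem of elimination theory, $\mathcal V_N$ is the set of common zeros of a
family of polynomials.

Let $P$ be one of these polynomials. The function
$P(Q_1(\lambda),\dots,Q_N(\lambda))$ is holomorphic on $\C^+$ and has
nontangential limits almost everywhere. If $\lambda$ is real and
$k(\lambda)\ge k$, then $\dim E^u(\w,\lambda)^\perp\ge n+k$. So
Proposition~\ref{3.real} shows that the limit is $0$ on a set of positive
measure. By {\bf p4}, the function is identically zero. Therefore
\[
 (Q_1(\lambda),\dots,Q_N(\lambda))\in\mathcal V_N
 \qquad\text{for all $\lambda\in\C^+$ and $N\ge1$}\,.
\]

{\bf Second step.} Fix $\lambda\in\C^+$. The sets of those $Y\in\mathcal G$ on
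which $Q_1(\lambda),\dots,Q_N(\lambda)$ vanish are compact, nonempty and
decreasing in $N$. Let $Y$ belong to all of them. By {\bf p1} and the density
of $(\w_j)$, $Q(\w,\wit\w,\lambda)$ vanishes on $Y$ for every
$\wit\w\in\mF(\w)$. By \eqref{3.Q}, it also vanishes on $\Pi(\w,\lambda)\,Y$,
which is a subspace of $l^+(\w,\lambda)$ of dimension at least $k$. We choose a
$k$-dimensional subspace of it, and let $\mA$ be the corresponding space of
solutions. The assertion follows from \eqref{3.born}.
\end{proof}

\section{Noise acting in degenerate directions}\label{sec4}
Let $H_0\in\mathfrak{sp}(n,\R)$ and $\G\ge0$ be constant matrices, and let
$\be_1,\dots,\be_p\in\R^{2n}$. We consider the systems
\begin{equation}\label{4.fam}
 \bz'=\Big(H_0+\lambda J^{-1}\G+\sum_{i=1}^p q_i(t)\,J^{-1}\be_i\be_i^T\Big)
 \,\bz\,,
\end{equation}
where $q=(q_1,\dots,q_p)$ is a stationary process with values in $[0,1]^p$,
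ergodic for the unit translation. Let $m_0$ be the induced measure on $\W$.

\begin{hipo}\label{4.hipo}
Hypothesis~\ref{2.hipo} holds; and, for $m_0$-a.e.~$\w$, the set $\mF(\w)$
contains every system obtained from $\w$ by replacing $q$ on $[0,\infty)$ by a
measurable function with values in $[0,1]^p$.
\end{hipo}

A solution of $\bz'=(H_0+\lambda J^{-1}\G)\,\bz$ is {\em invisible\/} if
$\be_i^T\bz\equiv0$ for all $i$. It then solves \eqref{4.fam} for every $q$.

\begin{teor}\label{4.main}
Suppose that Hypothesis~\ref{4.hipo} holds. For a.e.~$\lambda\in\R$, the
family \eqref{4.fam} has a zero Lyapunov exponent if and only if there exists
a nonzero bounded invisible solution.
\end{teor}
\begin{proof}
If no exponent vanishes, then almost no system of the family has a nonzero
bounded solution, and so there is no invisible one. To prove the converse, we
take $\w$ and $(\w_j)$ as in Proposition~\ref{3.real}, {\bf p3} and
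Hypothesis~\ref{4.hipo}, and write $Q_j(\lambda):=Q(\w,\w_j,\lambda)$.

{\bf First step.} For $\mu\in\C^+$, let $\mL(\mu)$ be the linear span of the
matrices $Q_j(\mu)$. It contains $Q(\w,\wit\w,\mu)$ for all
$\wit\w\in\mF(\w)$. We claim that it also contains
\[
 K_i(t,\mu):=\Pi^T(\w,\mu)\,U^T(t,\w,\mu)\,\be_i\be_i^T\,U(t,\w,\mu)\,
 \Pi(\w,\mu)\qquad\text{for $t\ge0$}\,.
\]
Let $\wit q\colon[0,\infty)\to[0,1]^p$ be measurable, and let
$\wit\w_s\in\mF(\w)$ have future $q+s(\wit q-q)$, where $0<s\le1$. By
\eqref{3.born}, {\bf p1} and the uniform decay of the Weyl solutions,
\[
 \lim_{s\to0^+}\frac1s\,Q(\w,\wit\w_s,\mu)=
 -\int_0^\infty\sum_{i=1}^p(\wit q_i(t)-q_i(t))\,K_i(t,\mu)\,dt\,.
\]
These matrices belong to $\mL(\mu)$. Subtracting two of them shows that the
integral of $K_i(\cdot,\mu)$ over any bounded interval of $[0,\infty)$ belongs
to $\mL(\mu)$, and the claim follows.

{\bf Second step.} Let $\nu$ be the maximum of $\dim\mL(\mu)$ on $\C^+$. After
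reordering, $Q_1,\dots,Q_\nu$ are linearly independent at some point. By
{\bf p4}, applied to a minor, their limits are linearly independent at
a.e.~real $\lambda$. On the other hand, $Q_1,\dots,Q_\nu,K_i(t,\cdot)$ are
linearly dependent on the whole of $\C^+$, and hence so are their limits.
Thus, for a.e.~real $\lambda$, each $K_i(t,\lambda)$ with $t\ge0$ rational is a
linear combination of the $Q_j(\lambda)$. By Proposition~\ref{3.real} it
vanishes on $E^u(\w,\lambda)^\perp$. That is,
\begin{equation}\label{4.inv}
 \be_i^T\,U(t,\w,\lambda)\,\bv=0\qquad\text{for all $i$, all $t\ge0$, and all }
 \bv\in l^+(\w,\lambda)\cap E^u(\w,\lambda)^\perp.
\end{equation}

By the Fubini theorem, for a.e.~$\lambda$ this holds for $m_0$-a.e.~$\w$. By
Lemma~\ref{2.lema}, the spaces $l^+\cap(E^u)^\perp$ form an invariant
subbundle of dimension $k(\lambda)$ of $E^u\oplus E^c$ which meets $E^u$
trivially. By {\bf p2} it is contained in $E^c$. So, if $k(\lambda)\ge1$,
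\eqref{4.inv} provides a nonzero invisible solution with forward exponent $0$.
The initial data of the invisible solutions form an invariant subspace of
$H_0+\lambda J^{-1}\G$, which therefore contains an eigenvector with imaginary
eigenvalue. This eigenvector gives the bounded invisible solution.
\end{proof}

\begin{nota}
(a)~The support condition holds if $q_i=f(X_i)$, where $f\colon\R\to(0,1)$ is a
homeomorphism and the $X_i$ are independent, nonzero, stationary Brownian
moving averages with continuous paths: see Cherny \cite{cher}. Their memory
can be arbitrarily long.

(b)~There are no nonzero invisible solutions for the system
$-\bv''+(B+q(t)\,\be\,\be^T)\,\bv=\lambda\bv$ if $\be$ is a cyclic vector of
the symmetric matrix $B$. The same is true of the scalar equation
$P(-d^2/dt^2)\,v+q(t)\,v=\lambda v$, where $P$ is a nonconstant real
polynomial. In both cases Hypothesis~\ref{2.hipo} holds by selfadjointness,
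and so a noise of this type leaves no zero exponent for a.e.~$\lambda$.
\end{nota}

\section{Determinism for difference operators}\label{sec5}
Let $(V(x))_{x\in\Z}$ be a stationary ergodic sequence of real symmetric
$d\times d$ matrices with $\n{V(x)}\le R$. Let $a_1,\dots,a_r$ be real numbers
with $a_r\ne0$. We consider on $\ell^2(\Z,\C^d)$ the operators $L+V$, where
\[
 (Lu)(x):=\sum_{j=1}^r a_j\,\big(u(x+j)+u(x-j)\big)\,.
\]
The transfer matrices of the equation $(L+V)\,u=\lambda u$ have $2n$ Lyapunov
exponents, with $n:=rd$. If none of them vanishes for a.e.~$\lambda$, then
almost surely there is no absolutely continuous spectrum. This is the
classical argument of Ishii and Pastur: see \cite{cala,kosi}.

The {\em prediction error\/} of the potential is the stationary sequence
\[
 \Xi_x:=V(x)-\E\big[\,V(x)\,|\;V(y),\ y<x\,\big]\,.
\]
The potential is {\em deterministic\/} if $\Xi_0=0$ almost surely. A subspace
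$A\subseteq\C^d$ is {\em predictable\/} if $\Xi_0$ vanishes on $A$ almost
surely; that is, if $\bu^TV(0)\,\bv$ is a function of the past for all
$\bu,\bv\in A$. The goal of this section is to prove the next two theorems.

\begin{teor}\label{5.scalar}
Let $d=1$, and suppose that $\gcd\{j\,|\;a_j\ne0\}=1$. If some Lyapunov
exponent vanishes on a set of real $\lambda$ of positive measure, then $V$ is
deterministic. In particular, if $V$ is not deterministic, then $L+V$ has
almost surely no absolutely continuous spectrum.
\end{teor}

\begin{teor}\label{5.strip}
Let $r=1$ and $a_1=1$. If at least $2k$ Lyapunov exponents vanish on a set of
real $\lambda$ of positive measure, then there exists a $k$-dimensional
predictable subspace of $\C^d$ which is invariant under the matrix
$\overline V:=\E[V(0)]$.
\end{teor}

\begin{coro}\label{5.coro}
Let $r=1$ and $a_1=1$, and let $B$ be a constant real symmetric matrix.
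\begin{itemize}
\item[\rm(i)] Suppose that $V(x)=B+\diag(v_1(x),\dots,v_d(x))$, and let
$\varrho$ be the rank of the covariance matrix of the diagonal of $\Xi_0$.
Then at least $\varrho$ exponents are positive for a.e.~$\lambda$. In
particular, there is no absolutely continuous spectrum unless some nontrivial
linear combination of $v_1(0),\dots,v_d(0)$ is a function of the past.
\item[\rm(ii)] Suppose that $V(x)=B+q(x)\,\be\,\be^T$, where $\be\in\R^d$ is
nonzero and the scalar sequence $q$ is not deterministic. Let $N$ be the
largest $B$-invariant subspace of $\R^d$ orthogonal to $\be$. Then, for
a.e.~$\lambda$, the number of zero exponents is twice the number of
eigenvalues $\beta$ of $B|_N$ with $|\lambda-\beta|<2$, counted with
multiplicity.
\end{itemize}
\end{coro}

The proofs require two auxiliary results, which we give first.

\subsection{Auxiliary results}
For a sequence $\psi$, we denote by $\n{\psi}_{\ge x}$ and $\n{\psi}_{>x}$ the
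$\ell^2$ norms of its restrictions to $y\ge x$ and $y>x$. A {\em Weyl
solution\/} is now a solution of $(L+V)\,\psi=\lambda\psi$ which is square
summable at $+\infty$. The first lemma translates Theorem~\ref{3.main}.

\begin{lema}\label{5.key}
Suppose that at least $2k$ exponents vanish on a set of positive measure.
Then, for almost every $V$ and every $\lambda\in\C^+$, there exists a
$k$-dimensional space $\mA$ of Weyl solutions such that, for all
$\psi,\phi\in\mA$ and all $x\ge0$,
\begin{equation}\label{5.est}
 |\psi^T(x)\,\Xi_x\,\phi(x)|\le 2R\,\n{\psi}_{>x}\n{\phi}_{>x}
 +\frac{4R^2}{\Ima\lambda}\,\n{\psi}_{\ge x}\n{\phi}_{\ge x}\,.
\end{equation}
\end{lema}
\begin{proof}
{\bf First step.} We write the equation in the form \eqref{2.fam}. The state
of a sequence $u$ at $x$ is $(u(x-r),\dots,u(x+r-1))$. On the states we have
the antisymmetric form
\[
 W_x(u,v):=\sum_{y<x\le y'\le y+r}a_{y'-y}\,
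 \big(u^T(y)\,v(y')-u^T(y')\,v(y)\big)\,,
\]
which is nondegenerate since $a_r\ne0$, and which satisfies
\[
 W_{x+1}(u,v)-W_x(u,v)=u^T(x)\,(Lv)(x)-(Lu)^T(x)\,v(x)\,.
\]
We choose real coordinates on the states in which this form is $\bz^TJ\,\bw$,
and let $S$ be the matrix which extracts $u(x)$ from the state. The transfer
matrix $T_0$ of the equation $Lu=0$ is then symplectic. One step of
$(L+V)\,u=\lambda u$ consists of subtracting $a_r^{-1}(\lambda-V(x))\,u(x)$
from $u(x-r)$ and then applying $T_0$. The first operation is $I_{2n}+N_x$,
where
\[
 N_x=J^{-1}S^T(\lambda-V(x))\,S\,,\qquad SN_x=0\,,\qquad N_x^2=0\,.
\]
We define $H^\lambda_\w:=2N_x$ on $[x,x+1/2)$. On $[x+1/2,x+1)$ we take
$\G_\w=0$ and a fixed bounded Hamiltonian coefficient with transition matrix
$T_0$, which exists since the real symplectic group is connected. This gives a
family \eqref{2.fam} with the same exponents, in which the past at time $x$ is
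$(V(y))_{y<x}$, and $S\,\bz(t)=u(x)$ on $[x,x+1/2]$.

A nonzero bounded solution of $(L+V)\,u=\lambda u$ is either an eigenvector or
gives a Weyl sequence by truncation, so $\lambda$ must be real. By
Remark~\ref{2.nota}(b), Hypothesis~\ref{2.hipo} holds.

{\bf Second step.} Let $\mA$ be given by Theorem~\ref{3.main}. Let $\wit V$
belong to the support of the conditional law of the potential given
$(V(y))_{y<x}$, so that it is a possible future by {\bf p3}. The difference
$D:=\wit V-V$ vanishes for $y<x$. The Weyl solution for $\wit V$ associated to
$\phi\in\mA$ is
\[
 \wit\phi=\phi-(L+\wit V-\lambda)^{-1}D\phi\,,
\]
and Theorem~\ref{3.main} says that
$\sum_{y\ge x}\psi^T(y)\,D(y)\,\wit\phi(y)=0$. Since $\n{D}\le2R$ and the
resolvent has norm at most $1/\Ima\lambda$, the number
$|\psi^T(x)\,D(x)\,\phi(x)|$ is bounded by the right-hand side of
\eqref{5.est}. The average of $D(x)$ for the conditional law is $-\Xi_x$, and
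this proves the lemma.
\end{proof}

In the scalar case we need to know that a Weyl solution cannot be
concentrated on a sublattice.

\begin{lema}\label{5.decay}
Let $d=1$ and $a_r=1$, and suppose that $\gcd\{j\,|\;a_j\ne0\}=1$. There exist
a ray in $\C^+$ issuing from $0$ and a constant $C$ with the following
property. If $\lambda$ lies on the ray, $\ep:=|\lambda|^{-1/r}$ is small
enough, and $\psi$ is a nonzero Weyl solution for a potential bounded by $R$,
then
\[
 0<|\psi(y+1)|\le C\ep\,|\psi(y)|\qquad\text{for all large enough $y$}\,.
\]
\end{lema}
\begin{proof}
{\bf First step.} Let $P(w):=\sum_{j=1}^r a_j(w^j+w^{-j})$. There is a function
$h(\zeta)=\zeta+O(\zeta^2)$, holomorphic near $0$, with
$P(h(\zeta))=\zeta^{-r}$. If $\lambda=\zeta^{-r}$ is large, the $2r$ roots of
$P(w)=\lambda$ are the small ones $h(\vartheta\zeta)$, where $\vartheta^r=1$,
and their reciprocals.

Let $\vartheta^r=1$ with $\vartheta\ne1$, and define
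$g(\zeta):=h(\vartheta\zeta)/(\vartheta h(\zeta))-1$. The order of the zero of
$g$ at $0$ is at most $r-1$. Otherwise,
\[
 P(h(\zeta))=P(h(\vartheta\zeta))=P(\vartheta h(\zeta))+O(1)\,,
\]
so $P(\vartheta w)-P(w)$ would be bounded near $0$. This would give
$\vartheta^j=1$ whenever $a_j\ne0$, against the hypothesis. Thus
$g(\zeta)=b\,\zeta^s+O(\zeta^{s+1})$ with $b\ne0$ and $1\le s\le r-1$, and
$|1+g(\zeta)|=1+\Rea(b\,\zeta^s)+O(|\zeta|^{s+1})$. The term
$\Rea(b\,\zeta^s)$ vanishes only on finitely many rays. We can therefore choose
a ray of values of $\zeta$, with $\zeta^{-r}\in\C^+$, along which the roots
can be ordered so that
\begin{equation}\label{5.gap}
 |w_j|\ge(1+\gamma)\,|w_{j+1}|\quad\text{for $1\le j<2r$}\,,\qquad
 \text{where }\gamma:=\gamma_0\,\ep^{r-1}.
\end{equation}
Here $\gamma_0\in(0,1)$ is a constant, and $\ep=|\zeta|$ is small.

{\bf Second step.} We define $c_1(y),\dots,c_{2r}(y)$ by
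$\psi(y+i)=\sum_j c_j(y)\,w_j^{\,i}$ for $-r\le i<r$. By Lagrange
interpolation, $\sum_j w_j^{\,i}/P'(w_j)$ is $0$ for $-r\le i<r-1$ and $1$ for
$i=r-1$. So the equation becomes
\[
 c_j(y+1)=w_j\,c_j(y)-\frac{V(y)\,\psi(y)}{P'(w_j)}\,,\qquad
 \psi(y)=\sum_jc_j(y)\,.
\]
Since $|w_jP'(w_j)|\sim r\ep^{-r}$ for every root, we get
\begin{equation}\label{5.rec}
 c_j(y+1)=w_j\,\big(c_j(y)+\theta_j(y)\big)\,,\qquad
 |\theta_j(y)|\le\eta\,\max_i|c_i(y)|\,,
\end{equation}
with $\eta=O(\ep^r)$. Note that $\eta/\gamma\to0$ as $\ep\to0$.

Let $\delta:=1/(4r)$, and for $1\le j<2r$ let
$\rho_j:=\max_{i>j}|c_i|/\max_{i\le j}|c_i|\in[0,\infty]$. If
$\rho_j(y)\le1/\delta$, then \eqref{5.gap} and \eqref{5.rec} give
\[
 \rho_j(y+1)\le\frac{\rho_j(y)+\eta/\delta}{(1+\gamma)(1-\eta/\delta)}
 \le\frac{\max(\rho_j(y),\delta)}{1+\gamma/2}
\]
for small $\ep$. Hence either $\rho_j(y)>1/\delta$ for all $y$, or
$\rho_j(y)\le\delta$ for all large $y$. Let $j$ be the first index with the
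second behavior, or $j=2r$ if there is none. For large $y$ we have
$|c_i(y)|\le\delta\,|c_j(y)|$ for all $i\ne j$, and so
$|\psi(y)|/|c_j(y)|\in[1/2,3/2]$. By \eqref{5.rec},
\[
 \tfrac14\,|w_j|\,|\psi(y)|\le|\psi(y+1)|\le4\,|w_j|\,|\psi(y)|\,.
\]
Since $\psi$ is square summable at $+\infty$, $w_j$ is one of the small roots.
The lemma is proved.
\end{proof}

\subsection{Proofs of the main results}
In what follows, $C$ denotes constants which depend neither on $\lambda$ nor
on $x$.

\begin{proof}[Proof of Theorem~\ref{5.scalar}]
After dividing the operator by $a_r$ we can assume that $a_r=1$. We fix a
potential for which Lemma~\ref{5.key} holds with $k=1$, and for which
$\limsup_{x\to\infty}|\Xi_x|$ is the essential supremum of $|\Xi_0|$. Take
$\lambda$ as in Lemma~\ref{5.decay}, and a nonzero $\psi\in\mA$. For large $x$
we have $\psi(x)\ne0$ and $\n{\psi}_{>x}\le C\ep\,|\psi(x)|$. In addition,
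$1/\Ima\lambda\le C\ep^r$ on the ray. So \eqref{5.est} with $\phi=\psi$ gives
$|\Xi_x|\le C(\ep^2+\ep^r)$ for all large $x$. Since $\ep$ is arbitrarily
small, $\Xi_0=0$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{5.strip}]
For a $k$-dimensional subspace $A\subseteq\C^d$, let $f_x(A)$ be the norm of
the restriction of the bilinear form $\Xi_x$ to $A$. These functions are
bounded and Lipschitz on the Grassmannian, uniformly in $x$ and $V$. So we can
fix a potential for which Lemma~\ref{5.key} holds, and for which the Birkhoff
averages of $V(x)$ and of $f_x(A)$, for every $A$, converge to their
expectations.

{\bf First step.} Let $\lambda=i\rho$ with $\rho$ large, and let $\psi$ be a
Weyl solution. Solving the equation on the half-line $y>x$ gives
$\n{\psi}_{>x}\le\n{\psi(x)}/\rho$ and $\psi(x+1)=-G_x\psi(x)$. Here $G_x$ is a
block of the resolvent on that half-line, and so $\n{G_x}\le1/\rho$. Hence
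$(\lambda-V(x)+G_x)\,\psi(x)=\psi(x-1)$; that is,
\begin{equation}\label{5.slow}
 \lambda\,\psi(x)=\Big(I_d+\frac{V(x)}{i\rho}+O(\rho^{-2})\Big)\,\psi(x-1)\,,
\end{equation}
where the matrix does not depend on $\psi$. Let $\mA$ be the space provided by
Lemma~\ref{5.key}. A Weyl solution which vanishes at one point is zero, and so
$A_\rho(x):=\{\psi(x)\,|\;\psi\in\mA\}$ has dimension $k$. By \eqref{5.est},
\begin{equation}\label{5.small}
 f_x(A_\rho(x))\le C/\rho\qquad\text{for all $x\ge0$}\,.
\end{equation}

{\bf Second step.} We let $\rho\to\infty$ along a sequence for which
$A_\rho(0)$ has a limit $A_0$. For fixed $s\ge0$ and small $\delta>0$, the
product of the matrices of \eqref{5.slow} over $s\rho<x\le(s+\delta)\rho$ is
$I_d-i\delta\overline V+O(\delta^2)+o(1)$, by the convergence of the Birkhoff
averages. It follows that
\[
 A_\rho(\lfloor s\rho\rfloor)\to A(s):=e^{-is\overline V}A_0
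 \qquad\text{for each $s\ge0$}\,.
\]
For $s\rho<x\le(s+\delta)\rho$, the distance from $A_\rho(x)$ to $A(s)$ is at
most $C\delta+o(1)$. So $f_x(A(s))\le C\delta+o(1)$, by \eqref{5.small}.
Averaging over these $x$ yields $\E[f_0(A(s))]\le C\delta$. Since $\delta$ is
arbitrary, $A(s)$ is predictable for all $s\ge0$.

{\bf Third step.} Let $X$ belong to the support of the law of $\Xi_0$, and let
$\bu,\bv\in A_0$. The entire function
$\tau\mapsto\bu^Te^{\tau\overline V}X\,e^{\tau\overline V}\bv$ vanishes on a
half-line, and hence everywhere. Thus $e^{\tau\overline V}A_0$ is predictable
for all real $\tau$. Since $\overline V$ is real and symmetric, the Pl\"ucker
vector of this space is a finite sum of real exponentials in $\tau$ with
constant coefficients. So the space has a limit as $\tau\to\infty$. The limit
is predictable, has dimension $k$, and is invariant under $\overline V$.
\end{proof}

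\begin{proof}[Proof of Corollary~\ref{5.coro}]
(i) Suppose that $2k$ exponents vanish on a set of positive measure, and let
$A$ be given by Theorem~\ref{5.strip}. After permuting the coordinates, $A$
has a basis $\bu^1,\dots,\bu^k$ with $u^j_i=\delta_{ij}$ for $i\le k$. The $k$
vectors $((u^j_1)^2,\dots,(u^j_d)^2)$ are linearly independent. They
annihilate the diagonal of $\Xi_0$ almost surely, and so they belong to the
kernel of its covariance matrix. Hence $\varrho\le d-k$.

(ii) The operator is the direct sum of its restrictions to the sequences with
values in $N$ and in the Euclidean complement of $N$. The first summand has
constant coefficients, and it provides the stated number of zero exponents. We
apply Theorem~\ref{5.strip} to the second one. Since $q$ is not deterministic,
a predictable subspace is annihilated by $\be^T$. If it is invariant under
$\overline V=B+\E[q(0)]\,\be\,\be^T$, then it is invariant under $B$. So it is
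contained in the complexification of $N$, and hence it is zero. Thus the
second summand has no zero exponent for a.e.~$\lambda$.
\end{proof}

We end with some examples, which show the scope and the sharpness of the
results.
\begin{list}{}{\leftmargin 12pt}
\item[-] The bound in Corollary~\ref{5.coro}(i) is attained for every
$\varrho$. Take $B=0$, with $\varrho$ rows of independent, identically
distributed, nonconstant variables and the other rows zero. For $|\lambda|<2$,
exactly $\varrho$ exponents are positive.
\item[-] For the strip $\Z\times\{1,\dots,d\}$, $B$ is the adjacency matrix of
a path, and the first coordinate vector is cyclic. By
Corollary~\ref{5.coro}(ii), any nondeterministic potential carried by one
boundary row makes $d$ exponents positive for a.e.~$\lambda$. If $d=3$ and the
potential is carried by the middle row, then $N$ is spanned by $(1,0,-1)^T$,
and two exponents vanish for $|\lambda|<2$.
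\item[-] The condition on the greatest common divisor in
Theorem~\ref{5.scalar} is needed. Let $r=2$, $a_1=0$ and $a_2=1$. Let $V$ be
zero on the sites of one parity, chosen at random, and independent and
identically distributed on the others. The free sublattice gives zero
exponents for $|\lambda|<2$.
\item[-] A sequence with finitely many values is deterministic if and only if
it has zero entropy. So, in Theorem~\ref{5.scalar}, such a potential can have
absolutely continuous spectrum only if its entropy is zero.
\end{list}

\begin{nota}
The conclusions refer to almost every real $\lambda$, as in Kotani's theorem.
The proof uses many futures of one typical past, and so it gives no
information on deterministic coefficients. In particular, it does not decide
whether an aperiodic potential with finitely many values and zero entropy can
have absolutely continuous spectrum in the setting of
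Theorem~\ref{5.scalar} with $r>1$.
\end{nota}

\end{document}
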